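\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\St}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
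\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}

\title{Almost reducibility in every dimension and the classification\\
of analytic compact cocycles at every irrational frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an analytic one-frequency cocycle in a real reductive group is
almost reducible on a finite cover if and only if its accelerations vanish.
This holds for every irrational frequency and up to the largest possible strip.
Together with a rigidity theorem for the dynamical degree, it gives normal forms
for all analytic cocycles in compact connected groups. In particular, we remove
the recurrent Diophantine condition from the classification of
$\SO(3,\R)$-cocycles by Hou, Pan and Zhou, and from Krikorian's theorem on the
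density of reducible cocycles.
\end{abstract}

\section{Introduction}

For a circle diffeomorphism, the rotation number selects a model, and the
arithmetic of that number decides how regular the conjugacy to the model is.
One would like a similar picture for quasi-periodic cocycles: a few invariants
should select a model at every frequency, and the role of arithmetic should be
explicit. We obtain such a picture for analytic cocycles in compact groups.

Let $\T=\R/\Z$, $\al\in\R\setminus\Q$, and let $G\subset\GL(s,\R)$ be a closed
subgroup. A map $A:\T\to G$ defines the \emph{cocycle}
$(\al,A):(x,v)\mapsto(x+\al,A(x)v)$. We write its iterates as
$(\al,A)^n=(n\al,A_n)$, $n\in\Z$. The \emph{conjugate} of $A$ by $B$ is
\[
 A^B(z)=B(z+\al)^{-1}A(z)B(z).
\]
For $0<h\le\infty$ put $\St_h=\{|\Im z|<h\}$ and $\|F\|_h=\sup_{\St_h}\|F\|$.
For a positive integer $\chi$, let $C^\om_h(\chi\T,G)$ be the space of
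$\chi$-periodic holomorphic maps $\St_h\to\GL(s,\C)$ that send $\R$ into $G$,
with the topology of locally uniform convergence. We say that $(\al,A)$ is
\emph{almost reducible on $\St_h$ with period $\chi$} if
$\|A^{B_n}-C\|_h\to0$ for some $B_n\in C^\om_h(\chi\T,G)$ and $C\in G$.
The strip is not allowed to shrink with $n$.

\subsection{Accelerations}

The Lyapunov exponents $L_1(y)\ge\dots\ge L_s(y)$ of an analytic cocycle at
height $y$ are defined by
\[
 L^k(y)=L_1(y)+\dots+L_k(y)=\lim_{n\to\infty}\frac1n\int_\T
 \ln\|\Lambda^kA_n(x+iy)\|\,dx .
\]
The \emph{accelerations} $\om_k$ and $\om^k$ of \cite{A15,AJS} are the right
derivatives of $L_k/2\pi$ and $L^k/2\pi$ at $0$. When $G$ is compact, all
$L_k(0)$ vanish, and we set
\[
 h_*=\sup\{h:\ A\in C^\om_h(\T,G)\text{ and every $L_k$ is linear on }[0,h)\}.
\]
By quantization of the accelerations, $h_*>0$.

For $G=\SO(3,\R)$ the accelerations are $(\om_1,0,-\om_1)$. Put
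\[
 J=\begin{pmatrix}0&1&0\\-1&0&0\\0&0&0\end{pmatrix},\qquad R(t)=\exp(2\pi tJ).
\]
Hou, Pan and Zhou \cite{HPZ} showed that $\om_1=0$ leads to almost
reducibility, on strips whose widths may tend to zero. They also showed that if
$\om_1\ne0$ and $\al$ is recurrent Diophantine, then the cocycle is analytically
conjugate to $(\al,R(\om_1x+c))$. They asked about the remaining frequencies.
Our first theorem answers this question. Let $q_n$ be the continued fraction
denominators of $\al$, and let $\beta(\al)=\limsup_n q_n^{-1}\ln q_{n+1}$.

\begin{Main}\label{A}
Let $\al\in\R\setminus\Q$ and $A\in C^\om(\T,\SO(3,\R))$.
\begin{enumerate}
\item If $\om_1=0$, then $(\al,A)$ is almost reducible on $\St_h$ for every
$h<h_*$. The period is $1$ if $A$ is homotopic to a constant, and $2$ otherwise.
Conversely, almost reducibility on some strip implies $\om_1=0$.
\item If $\om_1=d\neq0$, there are $B\in C^\om_{h_*}(\T,\SO(3,\R))$ and a
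function $\ph:\T\to\R$, holomorphic on $\St_{h_*}$, such that
\[
 A^B(z)=R(dz+\ph(z)).
\]
The integer $d$ and the class of $\ph$ modulo
$\Z+\al\Z+\{\psi(\cdot+\al)-\psi:\psi\in C^\om(\T,\R)\}$ form a complete
invariant of analytic conjugacy.
\item If $d\ne0$ and $\beta(\al)<2\pi h_*$, then $\ph$ can be taken constant,
with $B$ holomorphic on $\St_{h_*-\beta(\al)/2\pi}$. If
$0<2\pi h\le\beta(\al)$, then for each integer $d\ge1$ there is a cocycle with
$\om_1=d$ and $h_*\ge h$ that is not analytically conjugate to any
$(\al,R(dx+c))$.
\end{enumerate}
\end{Main}

Thus the normal form of \cite{HPZ} holds for all cocycles with $\om_1\neq0$
exactly when $\beta(\al)=0$.

Part (1) does not depend on compactness or on the dimension. We call
$G\subset\GL(s,\R)$ \emph{reductive} if it is defined by polynomial equations
and is stable under transposition. Examples are all closed subgroups of
$\mathrm O(s)$, and $\GL(s,\R)$, $\SL(s,\R)$, $\mathrm{Sp}(2m,\R)$. Through
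$\GL(m,\C)\subset\GL(2m,\R)$, the groups $\GL(m,\C)$ and $\mathrm U(m_1,m_2)$
are included as well. The next theorem is Avila's Almost Reducibility
Conjecture for all these groups.

\begin{Main}\label{B}
For every reductive $G\subset\GL(s,\R)$ there is an integer $\chi=\chi_G\ge1$
with the following property. For $\al\in\R\setminus\Q$ and
$A\in C^\om_{h_0}(\T,G)$, the following are equivalent.
\begin{enumerate}
\item $L_1,\dots,L_s$ are constant on $(-h_0,h_0)$.
\item $(\al,A)$ is almost reducible on $\St_h$ with period $\chi$, for every
$h<h_0$.
\item There is a compact set $K\subset G$ such that, given $h<h_0$ and $N\ge1$,
one can find $c>0$ and, for all large $n$, $B_n\in C^\om_h(\chi\T,G)$ and
$C_n\in K$ with
\begin{equation}\label{quant}
 b_n:=\|B_n\|_h+\|B_n^{-1}\|_h\le e^{q_n/N},\qquad
 b_n^N\,\|A^{B_n}-C_n\|_h\le e^{-cq_n}.
\end{equation}
\end{enumerate}
In particular, $(\al,A)$ is almost reducible on some strip if and only if all
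its accelerations vanish. If $G$ is compact and connected and $A$ is homotopic
to a constant, one can take $\chi=1$.
\end{Main}

\subsection{Dynamical degree}

Let $G\subset\SO(s,\R)$ be compact and connected, with Lie algebra $\fg$.
The \emph{dynamical degree} \cite{K01,Fra,Ka16} is the $L^2$ limit
\begin{equation}\label{deg}
 \cD=\lim_{n\to\infty}\frac1nA_n^{-1}A_n' .
\end{equation}
Its eigenvalues were identified with the accelerations in \cite{HPZ}. We show
that the function $\cD$ itself is always analytic, and that it determines the
model.

\begin{Main}\label{C}
Let $G\subset\SO(s,\R)$ be compact and connected, $\al\in\R\setminus\Q$ and
$A\in C^\om(\T,G)$. The limit \eqref{deg} is uniform, and $\cD$ extends
holomorphically to $\St_{h_*}$. Let $D=\cD(0)$, and let $H$ be the centralizer
of $D$ in $G$, with Lie algebra $\fh$.
\begin{enumerate}
\item There is $B\in C^\om_{h_*}(\T,G)$ such that $A^B\in C^\om_{h_*}(\T,H)$.
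\item For every $h<h_*$ there are $C\in H$ and $B_n\in C^\om_h(\chi\T,H)$ such
that $\|A^{BB_n}-e^{Dz}C\|_h\to0$. The period $\chi$ depends only on $G$.
\item If $H$ is a torus, then $e^D=I$ and $A^B(z)=\exp(Dz+\ph(z))$, where
$\ph:\T\to\fh$ is holomorphic on $\St_{h_*}$.
\end{enumerate}
\end{Main}

The width $h_*$ is optimal: by continuity of the Lyapunov exponents, convergence
to $e^{Dz}C$ on $\St_h$ forces every $L_k$ to be linear on $[0,h)$. The limit in
(2) cannot be replaced by an exact conjugacy, even for $D=0$ and Diophantine
$\al$ \cite{E02}.

Finite covers are also needed. The $\SO(3,\R)$-cocycle $\diag(1,-1,-1)R(x)$ has
a constant second iterate but is not homotopic to a constant, so it is not
almost reducible with period $1$; see \cite{Ka26}. The cocycle
$\left(\begin{smallmatrix}0&e^{2\pi ix}\\1&0\end{smallmatrix}\right)$ in
$\mathrm U(2)\subset\SO(4,\R)$ has accelerations $\pm\frac12$, so $e^D\ne I$.
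The statements on the period and on integrality in the first arXiv version of
\cite{HPZ} must be read with these exceptions in mind. Our proofs do not use
them.

\begin{cor}\label{dens}
Let $G$ be compact, connected and semisimple, and let $\al\in\R\setminus\Q$.
For each $h>0$, the cocycles with vanishing accelerations form an open and dense
subset of $C^\om_h(\T,G)$. The reducible maps $B(\cdot+\al)CB(\cdot)^{-1}$, with
$B\in C^\om(\T,G)$ and $C\in G$, are $C^\infty$-dense among the smooth maps
$\T\to G$ homotopic to a constant.
\end{cor}

\subsection{History and comments}

For recurrent Diophantine frequencies, the global theory of smooth compact
cocycles, including the density of reducible cocycles, is due to Krikorian
\cite{K01} and Fr\k{a}czek \cite{Fra} for $\SU(2)$, and to Karaliolios
\cite{Ka16} for semisimple groups. Karaliolios \cite{Ka26} also treats
$\SO(3,\R)$-cocycles of degree zero that are not homotopic to a constant. These
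works and \cite{HPZ} combine renormalization with a local KAM theorem. In
\cite{HPZ}, the local theorem near constants rests on the scheme of Hou and You
\cite{HY}.

For $\SL(2,\R)$, the Almost Reducibility Conjecture was proved by Avila
\cite{A10,A23}; see Ge \cite{Ge} for another approach. In higher dimension there
are perturbative results at Diophantine frequencies, such as \cite{Ch13}.
Recently Ge, Jitomirskaya and You \cite[Proposition 5.1]{GJY} used
renormalization to prove almost reducibility on a fixed strip, at every
irrational frequency, for the subcritical unitary cocycles arising in their
work on the Ten Martini problem. That result and \cite{HPZ} are the closest
predecessors of Theorem~\ref{B} in higher dimension. We know of no earlier
global result for general noncompact groups.

Our proofs use neither renormalization nor KAM iteration. For Theorem~\ref{B}
we build the conjugacy from approximate eigenfunctions, as Avila and
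Jitomirskaya \cite{AJ} did for Schr\"odinger cocycles. The new point is how these
are found. The Cayley--Hamilton theorem gives a polynomial in the transfer
operator, of degree $O(q_n)$, that almost annihilates a constant section. The
same is then true of $q_n$ rotated copies of this polynomial. In each disc of
radius about $1/q_n$ near the unit circle, one of the copies has a bounded
number of zeros, and a contour integral produces the eigenfunctions. The removal
of resonances on a finite cover is in the spirit of \cite{BG,Ch11}.

For Theorem~\ref{C} we adapt an idea of Avila \cite[Remark 13]{A15}, written out
by Xia and Xu \cite[Proposition 2.4]{XX}. For $\SL(2,\R)$-cocycles, at a
critical point of a complexified Lyapunov exponent, the invariant splitting
continues across the real axis. We observe that every unitary cocycle is such a
critical point, because it is a local maximum.

\section{Preliminary}

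We write $e(t)=e^{2\pi it}$, $e_k(z)=e(kz)$, $\sigma f=f(\cdot+\al)$ and
$\bar f(z)=\overline{f(\bar z)}$. The norm of $L^2(\T)$ is $\|\cdot\|_{L^2}$.

\subsection{Lie groups}\label{lie}

We use the following standard facts. If $G\subset\GL(s,\R)$ is reductive, there
are a rational representation $\rho$ of $\GL_s$ defined over $\R$ and a real
vector $\tau$ such that
\begin{equation}\label{stab}
 G=\{g\in\GL(s,\R):\rho(g)\tau=\tau\};
\end{equation}
see \cite[Theorem 3.8]{BH}. Like every algebraic orbit,
$\rho(\GL(s,\C))\tau$ is a locally closed complex submanifold.

In a compact connected group, the centralizer of an element of the Lie algebra
is connected. In a compact, connected and simply connected group, two commuting
elements lie in a common maximal torus \cite{Bo}.

\subsection{Continued fractions}

Let $\|t\|_\Z$ be the distance from $t$ to $\Z$. If $q=q_n$, then
\begin{equation}\label{sep}
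 \|k\al\|_\Z\ge\frac1{2q}\quad\text{and}\quad|e(k\al)-1|\ge\frac2q
 \qquad(0<|k|<q),
\end{equation}
\begin{equation}\label{dense}
 \min_{0\le k<q}\|t-k\al\|_\Z\le\frac2q\qquad(t\in\R).
\end{equation}
Also $\beta(\al)=\limsup_{k\to\infty}(-k^{-1}\ln\|k\al\|_\Z)$.

\subsection{Lyapunov exponents and domination}

A cocycle is \emph{$k$-dominated} if it has a continuous invariant splitting
$E^+\oplus E^-$ with $\dim E^+=k$ such that, at each point, some fixed iterate
expands every unit vector of $E^+$ strictly more than every unit vector of
$E^-$.

\begin{thm}[{\cite[Sections 1 and 6]{AJS}}]\label{ajs}
Let $\al\in\R\setminus\Q$, and let $A:\{y_0<\Im z<y_1\}\to\GL(s,\C)$ be
holomorphic and $1$-periodic.
\begin{enumerate}
\item Each $L^k$ is convex and piecewise affine, with slopes in
$\frac{2\pi}{s!}\Z$. The value $L^k(y)$ depends continuously on $A$.
\item If $L_k(y)>L_{k+1}(y)$ and $L^k$ is affine near $y$, then
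$(\al,A(\cdot+iy))$ is $k$-dominated. Domination is an open condition. The
projection onto $E^+$ along $E^-$ is holomorphic in $z$ and in any parameter on
which $A$ depends holomorphically.
\end{enumerate}
\end{thm}

\begin{lem}\label{split}
Suppose in addition that all $L_k$ are affine on $(y_0,y_1)$, and let
$\ell_1,\dots,\ell_r$ be the distinct functions among them. There is a
holomorphic $1$-periodic $W:\{y_0<\Im z<y_1\}\to\GL(s,\C)$ such that
$A^W=A^{(1)}\oplus\dots\oplus A^{(r)}$, where all exponents of $A^{(a)}$ at
height $y$ equal $\ell_a(y)$. For each $y$,
\[
 \sup_x\|A^{(a)}_n(x+iy)\|\le e^{n\ell_a(y)+o(|n|)}\qquad(n\to\pm\infty).
\]
\end{lem}

\begin{proof}
Two ordered affine functions that agree at an interior point agree everywhere.
So each gap persists on the whole interval, and Theorem~\ref{ajs} gives a
holomorphic invariant splitting. Holomorphic vector bundles over an annulus are
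trivial \cite[\S30]{Fo}, which gives $W$. Over a uniquely ergodic base, the top
exponent bounds the growth uniformly from above \cite{Fu}. Apply this to each
block and to its inverse.
\end{proof}

\section{Global results I. Vanishing accelerations}\label{sec3}

In this section $A:\St_{h_0}\to\GL(s,\C)$ is holomorphic and $1$-periodic, and
all $L_k$ are constant on $(-h_0,h_0)$. We show that $A$ is conjugate to a
constant once exponentially small errors are discarded.

\subsection{Moderate and negligible functions}\label{ring}

Fix a sequence $n_j\to\infty$ and a free ultrafilter $\cU$ on the indices $j$,
and write $q=q_{n_j}$. The objects constructed below depend on $j$, which we
omit from the notation. Limits, and the symbols $o$ and $O$, are taken along
$\cU$. A statement is said to hold if it holds for a set of $j$ belonging to
$\cU$. The ultrafilter only saves us from extracting subsequences repeatedly.

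A sequence $f$ of periodic holomorphic functions on $\St_{h_0}$ is
\emph{moderate} if $\|f\|_h\le e^{o(q)}$ for every $h<h_0$. It is
\emph{negligible} if for every $h<h_0$ there is $c>0$, independent of $j$, with
$\|f\|_h\le e^{-cq}$. The terminology is borrowed from Colombeau's generalized
functions.

Let $\cO$ be the ring of $1$-periodic moderate sequences modulo negligible ones,
and let $\K\subset\cO$ consist of the classes of sequences of constants. A
moderate constant $a$ that is not negligible satisfies $q^{-1}\ln|a|\to0$, so
$1/a$ is moderate. Hence $\K$ is a field.

The estimate $|\hat f(k)|\le\|f\|_he^{-2\pi h|k|}$ has three consequences.
\begin{itemize}
\item[(F1)] Multiplying the Fourier coefficients by numbers of modulus at most
$q$ preserves moderate sequences and negligible sequences.
\item[(F2)] If $f$ is moderate and $\epsilon>0$ is fixed, any part of its Fourier
series supported in $|k|\ge\epsilon q$ is negligible.
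\item[(F3)] If $f$ is moderate and $\|f\|_{L^2}\le e^{-cq}$ for some $c>0$, then
$f$ is negligible.
\end{itemize}
To get (F3) on $\St_h$, apply (F2) with $2\pi h\epsilon=c/2$.

Let $\cZ$ be the group of integer sequences $k=o(q)$. For $k\in\cZ$ the function
$e_k$ is a unit of $\cO$. We call $\la\in\K$ \emph{resonant} if $\la=e(k\al)$ in
$\K$ for some $k\in\cZ$. By \eqref{sep}, this $k$ is unique.

\begin{lem}\label{coh}
If $\la\in\K$ is not resonant, then $\sigma-\la$ is bijective on $\cO$. If
$\la=e(k\al)$ with $k\in\cZ$, then $\cO=\K e_k+(\sigma-\la)\cO$, and
$\ker(\sigma-\la)^p=\K e_k$ for every $p\ge1$.
\end{lem}

\begin{proof}
By (F2), only the frequencies $|k|<q/2$ matter. Among these, let $k_0$ minimize
$|e(k\al)-\la|$. By \eqref{sep}, all the others satisfy $|e(k\al)-\la|\ge1/q$.
By (F1), $\sigma-\la$ is therefore bijective on the space $\cO'$ of classes of
functions with $\hat f(k_0)=0$.

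If $k_0\notin\cZ$, then $\cO=\cO'$ by (F2), and $\la$ is not resonant. If
$k_0\in\cZ$, then $\cO=\K e_{k_0}\oplus\cO'$. On the first summand $\sigma-\la$
acts as the scalar $e(k_0\al)-\la\in\K$, which vanishes exactly when $\la$ is
resonant.
\end{proof}

The main result of this section is the following.

\begin{thm}\label{red}
There are $B\in\GL(s,\cO)$ and an upper triangular $C\in\GL(s,\K)$ such that
$AB=(\sigma B)C$. The diagonal entries $\la_1,\dots,\la_s$ of $C$ satisfy
$|\la_a|\to e^{L_a}$, and $C_{ab}=0$ whenever $\la_a\ne\la_b$.
\end{thm}

\subsection{Proof of Theorem~\ref{red}}

By Lemma~\ref{split} it suffices to treat one block. After dividing it by a
constant, we may assume that all exponents vanish. The maximum principle then
gives
\begin{equation}\label{subexp}
 \|A_n\|_h\le e^{o(|n|)}\qquad(n\to\pm\infty)\quad\text{for every }h<h_0 .
\end{equation}
Define the transfer operator by $(Tf)(z)=A(z-\al)f(z-\al)$, so that
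$T^nf=(A_nf)(\cdot-n\al)$. The key step is the next proposition, which we prove
in Section~\ref{keyproof}.

\begin{prop}\label{key}
Assume \eqref{subexp} and fix a unit vector $v\in\C^s$. There are constants
$m,c>0$, a family of $O(q^2)$ periodic holomorphic maps $v_Q:\St_{h_0}\to\C^s$,
and monic polynomials $r_Q$ of degree at most $m$, such that
\[
 \Big\|v-\sum_Qv_Q\Big\|_{L^2}\le e^{-cq},\qquad
 \max_Q\|r_Q(T)v_Q\|_{L^2}\le e^{-cq}.
\]
Moreover $\max_Q\|v_Q\|_h\le e^{o(q)}$ for every $h<h_0$, and all roots of the
$r_Q$ have modulus $e^{o(1)}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{red}]
\emph{Step 1: a flag.} We construct $f_1,\dots,f_s\in\cO^s$ and
$\la_1,\dots,\la_s\in\K$, with $|\la_a|\to1$, such that $\xi_0=1$ and
$\xi_a=f_1\wedge\dots\wedge f_a$ satisfy
\begin{equation}\label{flag}
 \xi_a\neq0,\qquad \xi_{a-1}\wedge(T-\la_a)f_a=0\qquad(1\le a\le s).
\end{equation}
Suppose that $\xi_{a-1}\ne0$ is given. Since $a-1<s$, some coordinate vector $v$
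has $\xi_{a-1}\wedge v\ne0$. Apply Proposition~\ref{key} and choose $Q$
maximizing $\|\xi_{a-1}\wedge v_Q\|_{L^2}$. There are only $O(q^2)$ terms, so
(F3) gives $\xi_{a-1}\wedge v_Q\ne0$ and $r_Q(T)v_Q=0$ over $\cO$.

The degree of $r_Q$ is bounded, hence constant along $\cU$. Apply the linear
factors of $r_Q(T)$ to $v_Q$ one at a time. Let $f_a$ be the last vector in this
chain with $\xi_{a-1}\wedge f_a\ne0$, and let $T-\la_a$ be the next factor. This
proves \eqref{flag}.

\emph{Step 2: invertibility.} Let $B$ have columns $f_1,\dots,f_s$. By
\eqref{flag} and induction, $Tf_1\wedge\dots\wedge Tf_a=\la_1\cdots\la_a\,\xi_a$.
Thus $\delta=\det B$ is nonzero and
\[
 (\det A)\,\delta=\la_1\cdots\la_s\,\sigma\delta .
\]
Since $L^s$ is constant, $\det A$ has winding number zero. So $\det A=e^\phi$
with $\phi$ periodic and holomorphic on $\St_{h_0}$. Put
\[
 \psi=\sum_{0<|k|<q}\frac{\hat\phi(k)}{e(k\al)-1}\,e_k .
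\]
By \eqref{sep} and dominated convergence, $\|\psi\|_h=o(q)$ for each $h<h_0$.
Hence $e^{\psi}$ is a unit, and $\det A=e^{\hat\phi(0)}e^{\sigma\psi-\psi}$ in
$\cO$. It follows that $\delta e^{-\psi}$ is a nonzero eigenvector of $\sigma$.
By Lemma~\ref{coh} it is a nonzero constant multiple of some $e_k$, $k\in\cZ$.
So $\delta$ is a unit and $B\in\GL(s,\cO)$. Now \eqref{flag} says that
$U=(\sigma B)^{-1}AB$ is upper triangular, with diagonal $\la_1,\dots,\la_s$.

\emph{Step 3: the entries above the diagonal.} Replacing $f_a$ by $e_kf_a$,
$k\in\cZ$, multiplies $\la_a$ by $e(-k\al)$. So we may assume that each ratio
$\la_a/\la_b$ is either equal to $1$ or not resonant.

Let $a<b$, and let $E_{ab}$ be the elementary matrix. Conjugation by $I+uE_{ab}$
replaces $U_{ab}$ by $U_{ab}-\la_b(\sigma-\la_a/\la_b)u$. All other entries that
it changes are farther from the diagonal. By Lemma~\ref{coh} we can make $U_{ab}$
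zero if $\la_a\ne\la_b$, and constant if $\la_a=\la_b$. Treating the entries in
order of increasing $b-a$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}\label{keyproof}

Fix $h\in(0,h_0)$. By \eqref{subexp} we can choose $\eta\to0$, with
$\eta\ge q^{-1/2}$, such that
\begin{equation}\label{eta}
 \|A_n\|_h\le e^{\eta(q+|n|)}\qquad\text{for all }n\in\Z .
\end{equation}
The same bound holds for the norm of $T^n$ on $L^2(\T,\C^s)$. Put
$\nu=s(4q+1)\le5sq$.

\begin{lem}\label{ann}
There is a polynomial $P$ of degree $\nu$, with $\max_{|\la|=1}|P(\la)|=1$, such
that the polynomials $P_k(\la)=P(e(-k\al)\la)$ satisfy
\[
 \max_{0\le k<q}\|P_k(T)v\|_{L^2}\le e^{-2\pi hq+o(q)} .
\]
\end{lem}

\begin{proof}
Define a Hilbert norm on $L^2(\T,\C^s)$ by
$|f|_*^2=\sum_{n\ge0}e^{-4\eta n}\|T^nf\|_{L^2}^2$. By \eqref{eta},
\[
 \|f\|_{L^2}\le|f|_*\le e^{o(q)}\|f\|_{L^2},\qquad |Tf|_*\le e^{2\eta}|f|_* .
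\]
Let $\cE$ be the space of $\C^s$-valued trigonometric polynomials of degree at
most $2q$. It has dimension $\nu$. Let $\Pi$ be the projection onto $\cE$ that is
orthogonal for $|\cdot|_*$. Take for $P$ the characteristic polynomial of
$\Pi T|_\cE$, rescaled to have maximum $1$ on the unit circle. Its coefficients
have modulus at most $1$.

Let $0\le k<q$ and $f=e_kv\in\cE$. Then
\begin{equation}\label{cov}
 T^nf=e(-nk\al)\,e_k\,T^nv .
\end{equation}
For $0\le n\le\nu$ we have $\|T^nv\|_h\le e^{o(q)}$. Truncating the Fourier series
of $T^nv$ at degree $q$ therefore gives
$|(I-\Pi)T^nf|_*\le e^{-2\pi hq+o(q)}$. In the telescoping identity
\[
 T^nf-(\Pi T)^nf=\sum_{l=1}^n(\Pi T)^{n-l}(I-\Pi)T^lf ,
\]
the powers of $\Pi T$ have norm at most $e^{2\eta\nu}=e^{o(q)}$. Since
$P(\Pi T)f=0$ by the Cayley--Hamilton theorem, we get
$\|P(T)f\|_{L^2}\le e^{-2\pi hq+o(q)}$, uniformly in $k$. Finally,
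$P(T)f=e_kP_k(T)v$ by \eqref{cov}.
\end{proof}

We now cut an annulus around the unit circle into cells. Modulo $2\pi i$, the
functions $\zeta\mapsto P_k(e^\zeta)$, $0\le k<q$, have at most $5sq^2$ zeros in
total. Call a horizontal or vertical line \emph{admissible} if its distance from
all these zeros is at least $q^{-4}$. In an interval of length $1/q$, the
abscissas or ordinates of the other lines have measure $O(q^{-2})$. So every such
interval contains an admissible one.

Hence we can choose a rectangle
\[
 t_-\le\Re\zeta\le t_+,\quad\theta\le\Im\zeta\le\theta+2\pi,
 \qquad\text{with }\pm t_\pm\in[2\eta,3\eta],
\]
and divide it by a grid into $O(q^2)$ rectangles with sides at most $3/q$, using
only admissible lines. The \emph{cells} $Q$ are the images of these rectangles
under $\exp$. They tile the annulus $\Sigma=\{e^{t_-}\le|\la|\le e^{t_+}\}$.

\begin{lem}\label{cell}
There is $m=m(s)$ such that, for each cell $Q$, some
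$P_Q\in\{P_0,\dots,P_{q-1}\}$ has at most $m$ zeros in $Q$, counted with
multiplicity, and satisfies $|P_Q|\ge e^{-o(q)}$ on $\partial Q$. The last bound
is uniform in $Q$.
\end{lem}

\begin{proof}
Let $M(t)=\max_{|\la|=e^t}|P(\la)|$. By the maximum principle, $M(t)$ is
nondecreasing and $e^{-\nu t}M(t)$ is nonincreasing. So $\ln M$ is
$\nu$-Lipschitz, and $M(0)=1$.

Let $\zeta_0$ lie in the rectangle corresponding to $Q$. By \eqref{dense} there
are $0\le k<q$ and $\zeta_1$ such that
\[
 \Re\zeta_1=\Re\zeta_0,\qquad|\zeta_1-\zeta_0|\le4\pi/q,\qquad
 |P_k(e^{\zeta_1})|=M(\Re\zeta_0)\ge e^{-3\eta\nu}.
\]
Take $P_Q=P_k$, and consider the entire function
$g(w)=P_k(e^{\zeta_1+w/q})/P_k(e^{\zeta_1})$. It satisfies $g(0)=1$ and
$|g(w)|\le e^{5s|w|}$. In the variable $w$, the rectangle lies in $|w|\le20$.

By Jensen's formula, the number of zeros $w_l$ of $g$ in $|w|\le30$ is at most a
constant $m(s)$. The function $g_1=g/\prod_l(w-w_l)$ has no zeros in this disc,
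and $|g_1(0)|\ge30^{-m}$. The maximum principle on $|w|\le31$ gives
$|g_1|\le e^{155s}$. By Harnack's inequality, $|g_1|\ge c(s)>0$ on $|w|\le20$.
On the boundary of the rectangle we have $|w-w_l|\ge q^{-3}$. Therefore
$|P_Q|\ge c(s)q^{-3m}e^{-3\eta\nu}$ on $\partial Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
For a polynomial $p$, write $p(\la)-p(X)=(\la-X)\Delta_p(\la,X)$. Define
\[
 R_Q(\la)=\frac{\Delta_{P_Q}(\la,T)v}{P_Q(\la)},\qquad
 v_Q=\frac1{2\pi i}\oint_{\partial Q}R_Q(\la)\,d\la .
\]
For $\la\in\Sigma$, the operator $\Delta_{P_Q}(\la,T)$ is a polynomial in $T$ of
degree less than $\nu$, with coefficients at most $\nu e^{3\eta\nu}=e^{o(q)}$.
By \eqref{subexp}, its norm is at most $e^{o(q)}$ on $L^2$, and for each
$\|\cdot\|_{h'}$ with $h'<h_0$. With Lemma~\ref{cell}, this gives
$\max_Q\|v_Q\|_{h'}\le e^{o(q)}$.

In the rest of the proof, an \emph{error} is a term of $L^2$ norm at most
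$e^{-2\pi hq+o(q)}$, uniformly in $Q$ and $\la$. We have
\begin{equation}\label{res}
 (\la-T)R_Q(\la)=v-\frac{P_Q(T)v}{P_Q(\la)},
\end{equation}
and on $\partial Q$ the last term is an error, by Lemmas~\ref{ann}
and~\ref{cell}. On a common edge of two cells $Q$ and $Q'$, the difference
\[
 R_Q(\la)-R_{Q'}(\la)=
 \frac{\Delta_{P_Q}(\la,T)P_{Q'}(T)v-\Delta_{P_{Q'}}(\la,T)P_Q(T)v}
 {P_Q(\la)P_{Q'}(\la)}
\]
is also an error.

The spectrum of $T$ on $L^2$ lies in the unit circle. On $\partial\Sigma$, the
Neumann series in $T$ or $T^{-1}$ and \eqref{eta} give
$\|(\la-T)^{-1}\|\le e^{o(q)}$. By \eqref{res}, $R_Q(\la)-(\la-T)^{-1}v$ is an
error on $\partial Q\cap\partial\Sigma$. When we sum over the cells, the interior
edges cancel up to errors. So, up to an error,
\[
 \sum_Qv_Q=\frac1{2\pi i}\oint_{\partial\Sigma}(\la-T)^{-1}v\,d\la=v .
\]

Let $r_Q$ be the monic polynomial whose roots are the zeros of $P_Q$ in $Q$, with
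multiplicity. By \eqref{res},
\[
 r_Q(T)R_Q(\la)=r_Q(\la)R_Q(\la)-\Delta_{r_Q}(\la,T)v
 +\frac{\Delta_{r_Q}(\la,T)P_Q(T)v}{P_Q(\la)} .
\]
The first two terms on the right are holomorphic in $\la\in Q$, and the third is
an error on $\partial Q$. Integrating over $\partial Q$ shows that $r_Q(T)v_Q$ is
an error. The proposition follows with $c=\pi h$.
\end{proof}

\section{Global results II. Nonvanishing accelerations}\label{sec4}

In this section $A$ is analytic and unitary on $\R$, so that
$A(z)^{-1}=A(\bar z)^*$. For $0\le y<h_*$ we have $L_k(y)=2\pi\om_ky$. On
$0<\Im z<h_*$, Lemma~\ref{split} gives complementary holomorphic projections
$\Pi_\om(z)$, indexed by the distinct values $\om$ among $\om_1,\dots,\om_s$,
such that $(\sigma\Pi_\om)A=A\Pi_\om$.

\begin{thm}\label{rig}
Each $\Pi_\om$ extends holomorphically to $\St_{h_*}$, with
$\Pi_\om(\bar z)^*=\Pi_\om(z)$. For every $h<h_*$, uniformly on $|\Im z|\le h$,
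\begin{equation}\label{growth}
 \|A_n(z)\Pi_\om(z)\|\le e^{2\pi n\om\Im z+o(|n|)}\qquad(n\to\pm\infty).
\end{equation}
Moreover, $\frac1nA_n^{-1}A_n'$ converges uniformly on $\R$ to
$\cD=-2\pi i\sum_\om\om\,\Pi_\om$.
\end{thm}

\subsection{Continuation across the real axis}

\begin{lem}\label{cont}
Suppose that $\om_k>\om_{k+1}$, and let $\Pi=\sum_{\om\ge\om_k}\Pi_\om$. Then
$\Pi$ extends holomorphically to $\St_{h_*}$, with $\Pi(\bar z)^*=\Pi(z)$.
\end{lem}

\begin{proof}
Fix $y_0\in(0,h_*)$. Let $W$ be a trigonometric polynomial that is skew-Hermitian
on $\R$, and put $A^t=Ae^{tW}$. Write $L^k(t,y)$ for the function $L^k$ of $A^t$.
For small $t$, the cocycle $A^t$ is $k$-dominated at all heights near $y_0$. Let
$\Pi^t$ be the corresponding projection, so that $\Pi^0=\Pi$.

By Lemma~\ref{split}, the range of $\Lambda^k\Pi$ has a nonvanishing periodic
holomorphic section $u_0$. Near height $y_0$, put $u_t=(\Lambda^k\Pi^t)u_0$. Then
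\begin{equation}\label{mult}
 (\Lambda^kA^t)u_t=m_t\,\sigma u_t,\qquad
 L^k(t,y)=\int_\T\ln|m_t(x+iy)|\,dx,
\end{equation}
where $m_t(z)$ is holomorphic in $(t,z)$ and does not vanish. The slope of
$L^k(t,\cdot)$ at $y_0$ is $-2\pi$ times the winding number of $m_t$. It is
therefore independent of $t$, and equal to $2\pi\om^k$.

For real $t$ the cocycle $A^t$ is unitary on $\R$, so $L^k(t,0)=0$. Convexity
gives
\[
 L^k(t,y_0)\le2\pi\om^ky_0=L^k(0,y_0).
\]
Thus $t=0$ is a local maximum, and $\partial_tL^k(0,y_0)=0$.

Differentiate the first identity of \eqref{mult} at $t=0$ and apply
$\Lambda^k(\sigma\Pi)$. Defining $b$ by $(\Lambda^k\Pi)\dot u_0=bu_0$, we get
$\dot m_0/m_0=\tr(\Pi W)+b-\sigma b$. Hence
\[
 \Re\int_\T\tr(\Pi W)(x+iy_0)\,dx=0 .
\]
Expand $\Pi=\sum_l\hat\Pi(l)e_l$ on $0<\Im z<h_*$, and take $W=Xe_{-l}-X^*e_l$
with $X$ an arbitrary complex matrix. We obtain
$\Re\tr\big((\hat\Pi(l)-\hat\Pi(-l)^*)X\big)=0$. So $\hat\Pi(l)=\hat\Pi(-l)^*$
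for all $l$.

For each $y\in(0,h_*)$ we have $\|\hat\Pi(l)\|=O(e^{-2\pi|l|y})$ as
$l\to-\infty$. By the symmetry just proved, the same holds as $l\to+\infty$.
The series therefore converges on $\St_{h_*}$, and its sum has the stated
symmetry.
\end{proof}

\subsection{Proof of Theorem~\ref{rig}}

The first assertion follows from Lemma~\ref{cont} by taking differences. By
analytic continuation, the extensions are still complementary invariant
projections.

On $\Im z=h$, the bound \eqref{growth} follows from Lemma~\ref{split}. On
$\Im z=-h$ it then follows from
\[
 \big(A_n(\bar z)\Pi_\om(\bar z)\big)^*=\Pi_\om(z)A_n(z)^{-1}
 =A_{-n}(z+n\al)\Pi_\om(z+n\al).
\]
So $F_n(z)=e(n\om z)A_n(z)\Pi_\om(z)$ has norm at most $e^{a_n}$ on
$\Im z=\pm h$, where $1\le a_n=o(|n|)$. It has norm $1$ on $\R$. The three lines
theorem gives $\|F_n(z)\|\le e^{a_n|\Im z|/h}$ for $|\Im z|\le h$, which proves
\eqref{growth}.

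Cauchy's estimate on discs of radius $h/a_n$ gives $\|F_n'\|\le3a_n/h=o(|n|)$ on
$\R$. Since $A_n$ is unitary there,
$\frac1nA_n^{-1}A_n'\Pi_\om\to-2\pi i\om\Pi_\om$ uniformly. Summing over $\om$
completes the proof. \qed

\section{Proof of main results}

\subsection{Proof of Theorem~\ref{B}}

Statement (3) implies (2), by passing to a subsequence along which $C_n$
converges. Statement (2) implies (1), because the exponents at each height are
invariant under conjugation and continuous (Theorem~\ref{ajs}). The functions
$L^k$ are even and piecewise affine, so (1) holds on some strip exactly when the
accelerations vanish. It remains to prove that (1) implies (3).

Take $\rho$ and $\tau$ as in \eqref{stab}. Let $\Omega\subset\Z^s$ consist of the
weights of the diagonal torus in $\rho$ and of the vectors
$\varepsilon_a\pm\varepsilon_b$, where $(\varepsilon_a)$ is the standard basis.
Let $\chi=\chi_G$ be a common multiple of the nonzero elementary divisors of all
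subgroups of $\Z^s$ generated by subsets of $\Omega$. Put
\[
 r_0=2\max_ke^{|L_k|},\qquad
 K=\{C\in G:\|C\|\le2r_0,\ |\det C|\ge r_0^{-s}\}.
\]
Suppose that (3) fails for some $h$ and $N$. Then there are $n_j\to\infty$ such
that \eqref{quant} cannot be achieved for $n=n_j$ with $c=1/j$. We use this
sequence in Section~\ref{ring}. Call a function \emph{small} if its norm on
$\St_h$ is at most $e^{-cq}$ for some $c>0$ independent of $j$. To reach a
contradiction, it suffices to find
\begin{equation}\label{goal}
 \hat B\in C^\om_h(\chi\T,G),\quad\hat C\in K,\qquad\text{with }
 \|\hat B^{\pm1}\|_h\le e^{o(q)}\text{ and }A^{\hat B}-\hat C\text{ small}.
\end{equation}

\emph{Step 1: removing resonances.} Take $B$ and $C$ from Theorem~\ref{red}. Put
$u_a=\la_a/|\la_a|$, and $u^w=\prod_au_a^{w_a}$ for $w\in\Z^s$. Let $\Gamma$ be
the group generated by those $w\in\Omega$ for which $u^w$ is resonant. The
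equation $u^w=e(k(w)\al)$ defines a homomorphism $k:\Gamma\to\cZ$. By the choice
of $\chi$, there is $\kappa\in(\chi^{-1}\cZ)^s$ such that
$k(w)=\langle w,\kappa\rangle$ on $\Gamma$. Set
\[
 E(z)=\diag\big(e(\kappa_1z),\dots,e(\kappa_sz)\big).
\]
Both $E$ and $E^{-1}$ are moderate and $\chi$-periodic. If $\la_a=\la_b$, then
$\kappa_a=\kappa_b$. Hence $E$ commutes with $C$.

The following identities hold modulo negligible terms. Put $V=\rho(B)^{-1}\tau$
and $Y=\bar B^{-1}B$. From $\rho(A)\tau=\tau$ and $\bar A=A$ we get
\[
 \sigma V=\rho(C)V,\qquad\sigma Y=\bar CYC^{-1}.
\]
The matrix $C$ is the product of $\diag(\la_a)$ and a unipotent matrix commuting
with it. So the component $V_w$ of weight $w$ is annihilated by a power of
$\sigma-\la^w$. Likewise, $Y_{ab}$ is annihilated by a power of
$\sigma-\bar\la_a/\la_b$.

By Lemma~\ref{coh}, such a component vanishes unless the corresponding eigenvalue
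is resonant. A resonant eigenvalue has modulus $1$, so it equals $u^w$ in the
first case and $(u_au_b)^{-1}$ in the second. In every case Lemma~\ref{coh} gives
\[
 V_w(z)=e(\langle w,\kappa\rangle z)V_w(0),\qquad
 Y_{ab}(z)=e(-(\kappa_a+\kappa_b)z)Y_{ab}(0).
\]
That is, $\rho(E)^{-1}V=V(0)$ and $EYE=Y(0)$. Define
\[
 B_1=BE\,B(0)^{-1},\quad C_1=B(0)E(\al)^{-1}CB(0)^{-1},\quad
 M_1=B(0)E(1)B(0)^{-1}.
\]
Then, modulo negligible terms,
\begin{gather}
 \bar B_1=B_1,\qquad\rho(B_1)^{-1}\tau=\tau,\qquad AB_1=(\sigma B_1)C_1,
 \label{inG}\\
 B_1(0)=I,\qquad B_1(z+1)=B_1(z)M_1,\qquad M_1^\chi=I,\qquad M_1C_1=C_1M_1.
 \label{mono}
\end{gather}

\emph{Step 2: an exactly $G$-valued conjugacy.} Choose a representative of $B_1$
and replace it by $(B_1+\bar B_1)/2$. It is now real on $\R$ and invertible on
$\St_h$, with $\|B_1^{\pm1}\|_h\le e^{o(q)}$. Also $\rho(B_1)^{-1}\tau-\tau$ is
small.

Let $\mathfrak m$ be a linear complement of $\fg$ in $\mathfrak{gl}(s,\R)$. The
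map $Z\mapsto\rho(e^Z)\tau$ is biholomorphic from a neighborhood of $0$ in
$\mathfrak m\otimes\C$ onto a neighborhood of $\tau$ in its complex orbit. It
commutes with complex conjugation. Hence
$\rho(B_1(z))^{-1}\tau=\rho(e^{Z(z)})\tau$, where $Z$ is holomorphic, small, real
on $\R$, and has the same period as $B_1$.

By \eqref{stab}, $B_2=B_1e^Z$ belongs to $C^\om_h(\chi\T,G)$, and $B_2-B_1$ is
small. Put $C_2=A^{B_2}(0)\in G$. By \eqref{inG}, both $A^{B_2}-C_2$ and
$C_2-C_1$ are small.

\emph{Step 3: a bounded constant.} We have $\|C_2\|\le e^{o(q)}$, and the
coefficients of the characteristic polynomials of $C_2$ and $C_1$ differ by small
amounts. So the eigenvalues of $C_2$ have moduli in $[1/r_0,r_0]$. By
Lemma~\ref{bdd}, there is $g\in G$ with $\|g^{\pm1}\|\le e^{o(q)}$ and
$g^{-1}C_2g\in K$. Then $\hat B=B_2g$ and $\hat C=g^{-1}C_2g$ satisfy
\eqref{goal}. This proves (3).

\emph{Step 4: period one.} Now let $G$ be compact and connected, and let $A$ be
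homotopic to a constant. Then $K=G$, and we must obtain \eqref{goal} with period
$1$. By \eqref{mono}, the pair $(B_2(1),C_2)\in G^2$ solves the equations
$M^\chi=I$, $MC=CM$ up to small errors. By the \L ojasiewicz inequality
\cite[\S2.6]{BCR}, it differs by a small amount from an exact solution
$(M_3,C_3)\in G^2$.

Lift $A$ and $B_2$ to maps $\tilde A,\tilde B$ from $\R$ to the universal cover
$\tilde G$. The map $\tilde A$ is $1$-periodic. By continuity, the functions
\[
 \tilde B(x)^{-1}\tilde B(x+1)\qquad\text{and}\qquad
 \tilde B(x+\al)^{-1}\tilde A(x)\tilde B(x)
\]
are uniformly close, in a bi-invariant metric, to fixed lifts $\tilde M$ and
$\tilde C$ of $M_3$ and $C_3$. Comparing the second function at $x$ and $x+1$
shows that the commutator of $\tilde M$ and $\tilde C$ is close to the identity.
It lies in the discrete kernel of $\tilde G\to G$, so it is the identity.

The group $\tilde G$ is the product of a vector group and a compact simply
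connected group. By Section~\ref{lie}, $M_3$ and $C_3$ lie in one maximal torus of
$G$. Write $M_3=e^X$, with $X$ in the Lie algebra of that torus and $\|X\|$
bounded in terms of $G$.

The map $B_3(z)=B_2(z)e^{-Xz}$ is $\chi$-periodic. Both $B_3(\cdot+1)-B_3$ and
$A^{B_3}-e^{\al X}C_3$ are small. So the $1$-periodic map
$\chi^{-1}\sum_{l=0}^{\chi-1}B_3(\cdot+l)$ differs from $B_3$ by a small term.
Applying the correction of Step 2 to it gives \eqref{goal} with period $1$. \qed

\subsection{Proof of Theorem~\ref{C}}

Theorem~\ref{rig} gives the statements about $\cD$. By \eqref{deg},
$\cD(x)\in\fg$ for real $x$. We also have $(\sigma\cD)A=A\cD$.

(1) We use Kato's parallel transport. The matrix $X_0=\sum_\om\Pi_\om'\Pi_\om$
satisfies $[X_0,\Pi_\om]=\Pi_\om'$, and hence $[X_0,\cD]=\cD'$. It is real on
$\R$, since $\overline{\Pi_\om(x)}=\Pi_{-\om}(x)$. The orthogonal projection
$\mathfrak{gl}(s,\R)\to\fg$ commutes with $\operatorname{ad}\fg$. Extend it
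complex linearly, and let $X$ be the image of $X_0$. Then $X$ is periodic and
holomorphic on $\St_{h_*}$, is $\fg$-valued on $\R$, and satisfies
$[X,\cD]=\cD'$.

Solve $B_0'=XB_0$ on $\St_{h_*}$ with $B_0(0)=I$. Then $B_0(\R)\subset G$,
$\cD=B_0DB_0^{-1}$, and $B_0(z+1)=B_0(z)B_0(1)$ with $B_0(1)\in H$. Since $H$ is
compact and connected, $B_0(1)=e^Z$ for some $Z\in\fh$. The map
$B(z)=B_0(z)e^{-Zz}$ is $1$-periodic, and $B^{-1}\cD B=D$. Hence $A^B$ commutes
with $D$.

(2) Put $p=s!$. The eigenvalues of $D$ are $-2\pi i\om_k$, so $e^{pD}=I$. Thus
$F(z)=e^{-Dz}A^B(z)$ belongs to $C^\om_{h_*}(p\T,H)$, and
\[
 (A^B)_n(z)=\exp\big((nz+\tfrac12n(n-1)\al)D\big)F_n(z).
\]
Applying \eqref{growth} on each eigenspace of $D$ gives $\|F_n\|_h\le e^{o(|n|)}$
for $h<h_*$. So all exponents of $F$ vanish on $(-h_*,h_*)$.

Apply Theorem~\ref{B} to the $H$-valued cocycle $(\al/p,F(p\,\cdot))$. We obtain
$B_n\in C^\om_h(p\chi_H\T,H)$ and $C\in H$ with $\|F^{B_n}-C\|_h\to0$. Since $B_n$
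commutes with $D$, we have $A^{BB_n}=e^{Dz}F^{B_n}$. There are only finitely many
centralizers $H$ up to conjugacy in $G$, so one period serves for all of them.

(3) If $H$ is a torus, the quantity in \eqref{deg} for $A^B$ is a Birkhoff
average of $(A^B)^{-1}(A^B)'$. It converges to $B^{-1}\cD B=D$. So this
$\fh$-valued function has mean $D$. Integrating it gives
$A^B(z)=\exp(Dz+\ph(z))$ with $\ph$ periodic. As $A^B$ is periodic too, $e^D=I$.
\qed

\subsection{Proof of Theorem~\ref{A}}

(1) This follows from Theorem~\ref{B}. If $A$ is not homotopic to a constant,
apply that theorem to $(\al/2,A(2\,\cdot))$. The latter is homotopic to a constant
because $\pi_1(\SO(3,\R))=\Z/2\Z$.

(2) The matrix $D$ is conjugate to $2\pi dJ$ in $\SO(3,\R)$, and the centralizer
of $J$ is the circle $R(\R)$. So Theorem~\ref{C}(3) gives the normal form, and
shows that $d$ is an integer.

The acceleration $d$ is invariant under conjugacy. For the model $R(dx+\ph(x))$,
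the limit \eqref{deg} is the constant $2\pi dJ$. Conjugation by $B$ changes $\cD$
into $B^{-1}\cD B$. So a conjugacy between two models commutes with $J$, and has
the form $R(kx+\psi(x))$ with $k\in\Z$ and $\psi\in C^\om(\T,\R)$. Such a map
changes $\ph$ into $\ph-k\al-(\sigma\psi-\psi)$ modulo $\Z$. This proves that the
invariant is well defined and complete.

(3) If $\beta(\al)<2\pi h_*$, the series
$\psi=\sum_{k\ne0}\hat\ph(k)(e(k\al)-1)^{-1}e_k$ converges on
$\St_{h_*-\beta(\al)/2\pi}$. Conjugation by $R(\psi)$ replaces $\ph$ by
$\hat\ph(0)$.

If $0<2\pi h\le\beta(\al)$, choose $n_j$ with
$q_{n_j}^{-1}\ln q_{n_j+1}\to\beta(\al)$, and put
\[
 \ph(x)=\sum_j\|q_{n_j}\al\|_\Z\cos(2\pi q_{n_j}x).
\]
This function is holomorphic on $\St_h$. The cocycle $R(dx+\ph(x))$ has
$L_1(y)=2\pi d|y|$ for $|y|<h$, so $\om_1=d$ and $h_*\ge h$. A solution of
$\sigma\psi-\psi=\ph$ would have $|\hat\psi(q_{n_j})|\ge1/(4\pi)$ for all $j$,
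which is impossible. By (2), the cocycle is not conjugate to any
$(\al,R(dx+c))$. \qed

\subsection{Proof of Corollary~\ref{dens}}

By Theorem~\ref{ajs}, the right slope of $L^k$ at any given height is upper
semicontinuous in $A$ and takes values in a discrete set. Since $\om^k\ge0$,
vanishing of the accelerations is an open condition. By minimizing $\sum_k\om^k$,
we also see that every nonempty open subset of $C^\om_h(\T,G)$ contains a map $A$
near which the accelerations are constant. We show that they vanish at such an
$A$.

Fix $0<y_0<y_1<\min(h,h_*)$. Let $W$ be a $\fg$-valued trigonometric polynomial,
and put $A^t=Ae^{tW}$ for small real $t$. For $A^t$, the right slope of $L^k$
equals $2\pi\om^k$ at $0$ and is at most $2\pi\om^k$ at $y_1$. So $L^k$ is linear
on $[0,y_1]$, and the degree $\cD^t$ of $A^t$ is holomorphic on $\St_{y_1}$.

On $\Im z=y_0$ we have $\cD^t-\cD=O(t)$, by Theorem~\ref{ajs}(2). By symmetry and
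the maximum principle, this holds on all of $\St_{y_0}$. Let $Z$ be a limit point
of $(\cD^t-\cD)/t$ as $t\to0$. The identity $(\sigma\cD^t)A^t=A^t\cD^t$ gives
\begin{equation}\label{cob}
 \cA Z-Z=[W,\cD],\qquad\text{where }\cA Z=A^{-1}(\sigma Z)A .
\end{equation}
The operator $\cA$ is unitary on the space of matrix-valued $L^2$ functions. By
linearity, \eqref{cob} also has a solution for $W=e_kX$, where $k\in\Z$ and
$X\in\fg$.

Let $\om\ne\om'$ and $f=\Pi_\om X\Pi_{\om'}$. Multiplying \eqref{cob} by $\Pi_\om$
on the left and $\Pi_{\om'}$ on the right shows that $e_kf$ lies in the range of
$\cA-I$ for every $k$. By \eqref{growth},
\[
 \|\cA^nf(z)\|\le e^{2\pi n(\om'-\om)\Im z+o(|n|)}\qquad(|\Im z|\le y_0).
\]
Shifting the contour, we see that
$c_n=\int_\T\tr\big((\cA^nf)(x)f(x)^*\big)\,dx$ decays exponentially as
$n\to\pm\infty$. Therefore
\[
 0=\lim_{N\to\infty}\frac1N\Big\|\sum_{n=0}^{N-1}\cA^n(e_kf)\Big\|_{L^2}^2
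 =\sum_{n\in\Z}c_ne(nk\al)\qquad(k\in\Z).
\]
The continuous function $\sum_nc_ne_n$ thus vanishes on a dense set. Hence
$c_0=\|f\|_{L^2}^2=0$. It follows that $\cD(x)$ commutes with every $X\in\fg$. As
$\fg$ is semisimple, $\cD=0$ and the accelerations vanish.

Finally, a smooth map homotopic to a constant can be $C^\infty$-approximated by
analytic ones, and so by an analytic map $A$ with vanishing accelerations.
Theorem~\ref{B}(3), with $\chi=1$ and $N=2$, gives
$B_n(\cdot+\al)C_nB_n^{-1}\to A$ uniformly on a fixed strip, and hence in
$C^\infty$. \qed

\appendix
\section{Bounded representatives of conjugacy classes}

The following lemma is a form of the minimal vector argument of Kempf and Ness.

\begin{lem}\label{bdd}
Let $G$ be reductive and $r_0>1$. There is $p$ such that every $C\in G$ whose
eigenvalues have moduli in $[1/r_0,r_0]$ admits $g\in G$ with
\[
 \|g^{-1}Cg\|<2r_0,\qquad\|g\|+\|g^{-1}\|\le(2+\|C\|)^p .
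\]
\end{lem}

\begin{proof}
The closure of the $G$-conjugacy class of $C$ lies in $G$. It contains an element
$C_0$ of minimal Hilbert--Schmidt norm. Minimality gives
$\tr\big(X(C_0C_0^T-C_0^TC_0)\big)=0$ for all $X\in\fg$.

Write $C_0C_0^T=e^{S_1}$ and $C_0^TC_0=e^{S_2}$, with $S_1,S_2$ symmetric. A
polynomial that vanishes at $e^{nS_a}$ for all integers $n$ vanishes at
$e^{tS_a}$ for all real $t$. Hence $S_1,S_2\in\fg$. Taking $X=S_1-S_2$ gives
\[
 \tr\big((S_1-S_2)(e^{S_1}-e^{S_2})\big)=0 .
\]
Since $S\mapsto\tr e^S$ is strictly convex on symmetric matrices, $S_1=S_2$. So
$C_0$ is normal, and $\|C_0\|\le r_0$. In particular, some $g\in G$ satisfies
$\|g^{-1}Cg\|<2r_0$.

Let $\gamma(C)$ be the infimum of $\|g\|+\|g^{-1}\|$ over such $g$. This function
is finite, upper semicontinuous and semialgebraic. Consider its supremum over the
compact set of matrices $C$ as in the statement with $\|C\|\le r$. This is a
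finite, nondecreasing, semialgebraic function of $r\ge1$. It therefore grows at
most polynomially \cite[\S2.6]{BCR}.
\end{proof}

\end{document}
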